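\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\ep}{\epsilon}
\newcommand{\pa}{\partial}
\newcommand{\E}{\mathcal{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\jy}{\langle y\rangle}
\newcommand{\pf}{\noindent{\bf Proof:}\quad}
\newcommand{\epf}{\hfill$\square$\medskip}

\begin{document}

\title{Divergence of the Born-Oppenheimer Expansion\\ for Diatomic Coulomb Molecules}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Born-Oppenheimer expansion of the vibration-rotation levels of a diatomic molecule with Coulomb interactions. We assume that the lowest electronic level in a symmetry class is simple and isolated, and has a unique, non-degenerate minimum. We prove that the expansion of every level diverges for every non-zero value of the mass ratio, and that it is not Borel summable. The cause is the collision of the two nuclei. The Borel transform of the series continues analytically along an interval $[0,S)$ and blows up at $S$, where $S$ is the Gamow action for the nuclei to tunnel to contact. We compute the exponent and the coefficient of this singularity. We also show that for every $t<S$ the series determines the exact energy up to $O(e^{-t/\ep^2})$, where $\ep^4$ is the electron to nuclear mass ratio.
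\end{abstract}

\section{Introduction and Background}

Born and Oppenheimer \cite{BO} proposed to compute the energy levels of a molecule as power series in $\ep$, the fourth root of the ratio of the electron mass to a nuclear mass. Their series is now known to be asymptotic. Combes, Duclos, and Seiler \cite{CDS} justified it through fourth order. Hagedorn obtained all orders, first for smooth potentials \cite{Hag1} and then for diatomic Coulomb systems \cite{Hag2}. Klein, Martinez, Seiler, and Wang \cite{KMSW} treated polyatomic Coulomb systems. Herman \cite{Her} showed, for smooth potentials, that an expansion to all orders survives at a Renner-Teller intersection. See \cite{Jec} for a survey.

These results do not say whether the series converges, or whether it can be summed to the energy in some other way. The closest work is that of Hagedorn and Toloza \cite{HT1,HT2}. For one nuclear degree of freedom and an analytic electronic Hamiltonian, they showed that optimal truncation gives an error $O(e^{-c/\ep^2})$ for some $c>0$. This rests on upper bounds for the coefficients. We know of no earlier lower bound for any Coulomb molecule. Divergence does not follow merely from the singular nature of the limit. For example, Kratzer's model $-\ep^4\pa_R^2+R^{-2}-R^{-1}$ of a diatomic molecule has the eigenvalues
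\[
-\left((2v+1)\ep^2+\sqrt{4+\ep^4}\right)^{-2},\qquad v=0,1,2,\dots,
\]
which are analytic at $\ep=0$.

In this paper we settle both questions for the full Coulomb Hamiltonian of a diatomic molecule, under the hypotheses of section \ref{model}. The series diverges factorially, and it is not Borel summable. The precise result is theorem \ref{main}. Unlike Kratzer's barrier $R^{-2}$, the Coulomb barrier between the nuclei can be crossed with finite action. The wave function therefore reaches $R=0$ with an exponentially small amplitude and is reflected there. The reflection coefficient has modulus one whatever the electrons do, and the reflected wave produces a singularity of the Borel transform.

The link between tunneling and large orders of perturbation theory goes back to Bender and Wu \cite{BW}. It was made rigorous in \cite{GGHS} for a different molecular series, the $1/R$ expansion of $\mathrm{H}_2^+$ with clamped nuclei. For scalar ordinary differential equations, Koike \cite{Koi} showed that a simple pole of the potential causes a Stokes phenomenon, as a turning point does. That is the one-channel form of our mechanism. We also use ideas from the WKB and tunneling analysis of Helffer and Sjostrand \cite{HS} and Martinez \cite{Mar}, and the Bessel approximation of Langer and Olver \cite{Olv}.

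The difficulty is that a molecule has infinitely many coupled electronic channels, including a continuum. We have no exponentially accurate way to separate them near the collision, and we avoid the need for one by making $s=\ep^{-2}$ complex. On rays close to the imaginary axis, the truncation error of the WKB series is smaller than the tunneling term. There we identify that term with a function $G(s)$ which is holomorphic in a whole quarter plane. On vertical lines, tunneling turns into oscillation and $G(s)$ is no longer exponentially small. There we compute it by a leading order argument, for which Lipschitz continuity of the electronic state at the collision is enough.

\section{Description of the Model and Statement of the Main Theorem}\label{model}

Consider $N\ge1$ electrons of unit mass, and two nuclei with charges $Z_1,Z_2>0$ and masses $m_1\ep^{-4}$, $m_2\ep^{-4}$. We normalize $m_1^{-1}+m_2^{-1}=2$. Let $x=R\hat x$, with $|\hat x|=1$, be the vector between the nuclei. Let $y=(y_1,\dots,y_N)$ be the electron positions relative to the nuclear center of mass. With $Z=Z_1Z_2$, the electronic Hamiltonian is
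\begin{gather*}
h(R)=h_{el}(R)+\frac ZR,\qquad h_{el}(R)=-\frac12\Delta_y+W(R),\\
W(R)=\sum_{i<j}\frac1{|y_i-y_j|}-\sum_j\left(\frac{Z_1}{|y_j-\frac{m_2}{m_1+m_2}x|}+\frac{Z_2}{|y_j+\frac{m_1}{m_1+m_2}x|}\right).
\end{gather*}
After we remove the total center of mass and multiply wave functions by $R$, the exact Hamiltonian of the molecule is
\begin{equation}
H(\ep)=\ep^4\,T+h,\qquad T=-\pa_R^2+B,\qquad B=\frac{L^2}{R^2}+\kappa P^2 .
\end{equation}
Here $L$ is the nuclear angular momentum, which acts on $\hat x$, $P=-i\sum_j\nabla_{y_j}$, and $\kappa=1/(2m_1+2m_2)$.

Let $\mathcal H_{el}=\bigwedge^NL^2(\R^3;\mathbb C^2)$, and let $\mathbf J=L+L_{el}$ be the total orbital angular momentum. A \emph{symmetry class} is a joint eigenspace $\K\subset L^2(S^2;\mathcal H_{el})$ of $\mathbf J^2$, $J_z$, the total electron spin and its $z$-component, inversion, and, for identical nuclei, the exchange $\hat x\mapsto-\hat x$. The energies do not depend on $J_z$, so we take $J_z=0$. Then $\K$ is invariant under complex conjugation. We fix such a class, regard $h(R)$ as an operator on $\K$, and regard $H(\ep)$ as an operator on $L^2((0,\infty);\K)$. Its form domain $\mathcal Q$ corresponds to the Sobolev space $H^1$ in $(x,y)$. Elements of $\mathcal Q$ vanish at $R=0$.

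We make two hypotheses.
\begin{itemize}
\item[(H1)] For each $R\ge0$, the bottom $\E_{el}(R)$ of the spectrum of $h_{el}(R)$ on $\K$ is a simple, isolated eigenvalue.
\item[(H2)] The function $\E(R)=\E_{el}(R)+Z/R$ attains its infimum at exactly one point $R_0$, with $\E''(R_0)>0$ and $\liminf_{R\to\infty}\E(R)>\E(R_0)$.
\end{itemize}
We subtract a constant from $h_{el}$ so that $\E(R_0)=0$. Thus $h\ge0$. Define
\begin{equation}\label{consts}
\omega=\sqrt{\E''(R_0)/2},\qquad S=2\int_0^{R_0}\sqrt{\E}\,dR,\qquad
\Lambda=\lim_{R\uparrow R_0}(R_0-R)\exp\left(\omega\int_0^R\frac{dR'}{\sqrt{\E(R')}}\right).
\end{equation}
All three numbers are finite and positive.

\begin{thm}\label{main}
Assume (H1) and (H2), and fix $v\in\{0,1,2,\dots\}$. For small $\ep$, let $E(\ep)$ be the $(v+1)$-st eigenvalue of $H(\ep)$ in the class $\K$. Write its Born-Oppenheimer expansion, and the Borel transform of that expansion, as
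\[
E(\ep)\sim\sum_{k=0}^\infty e_k\,\ep^{2k+2},\qquad b(t)=\sum_{k=0}^\infty\frac{e_k}{k!}\,t^k .
\]
\begin{enumerate}
\item The series $b(t)$ converges near $t=0$ and continues analytically along $[0,S)$. For each $t\in(0,S)$,
\begin{equation}\label{recover}
E(\ep)=\int_0^te^{-t'/\ep^2}\,b(t')\,dt'+O(e^{-t/\ep^2}).
\end{equation}
\item As $t\uparrow S$, $b(t)$ behaves like $C_v(S-t)^{-v-1/2}$, where
\[
C_v=\frac{\sqrt2\,\omega\,\Gamma(v+\frac12)}{\pi^{3/2}\,v!}\,\left(2\omega\Lambda^2\right)^{v+1/2}>0 .
\]
Precisely, for every $\varphi\in C_c^\infty(0,\infty)$,
\begin{equation}\label{blowup}
\lim_{\lambda\downarrow0}\ \lambda^{v+1/2}\int_0^\infty b(S-\lambda X)\,\varphi(X)\,dX=C_v\int_0^\infty X^{-v-1/2}\,\varphi(X)\,dX .
\end{equation}
\item In particular, $b$ is unbounded on $[0,S)$, and
\[
\limsup_{k\to\infty}\left(\frac{|e_k|}{k!}\right)^{1/k}\ \ge\ \frac1S .
\]
The Born-Oppenheimer expansion diverges for every $\ep\ne0$, and it is not Borel summable.
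\end{enumerate}
\end{thm}

\noindent Remarks:
\begin{enumerate}
\item For the ground electronic state of a one- or two-electron molecule that is neutral or positively charged, (H1) holds automatically for every $J$ (see the Appendix). This covers $\mathrm{H}_2^+$, $\mathrm{H}_2$, $\mathrm{HeH}^+$, and their isotopes. For more electrons, (H1) says that the lowest curve of the class stays isolated all the way to the united atom.

\item (H2) is the usual hypothesis of the time-independent theory. For $\mathrm{H}_2^+$ and $\mathrm{H}_2$ it agrees with accurate computations \cite{Wind,KW}, but we do not prove it for these molecules. In the Appendix we prove it for one electron and $Z_1=Z_2\in(0,1]$ outside a countable set. For those systems the theorem is unconditional.

\item The number $e^{-S/\ep^2}$ is the Gamow factor that governs the rate of nuclear fusion inside the molecule \cite{KN}. By (\ref{recover}), the series determines the energy essentially to that accuracy.

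\item The $e_k$ contain adiabatic, non-adiabatic, and rotational corrections of all orders. Nevertheless, $S$ and $C_v$ depend only on $v$ and the curve $\E$.

\item We do not claim that the radius of convergence of $b$ equals $S$, since there may be closer singularities off the positive axis. We also do not treat polyatomic molecules.
\end{enumerate}

The rest of the paper is arranged as follows. Section \ref{quasi} constructs exponentially accurate WKB quasimodes away from $R=0$. Section \ref{complex} continues the eigenvalue to complex $\ep$ and isolates the tunneling term. Section \ref{collision} computes that term, and section \ref{proof} proves the main theorem.

\section{The Construction of the Quasimodes}\label{quasi}

We adopt the following notation.
\begin{enumerate}
\item $s=\ep^{-2}=\sigma+i\tau$ and $A(s)=s^{-1}T+sh$. For real $s$, $A(s)=sH(\ep)$.
\item $(g_1,g_2)=\langle\overline{g_1},g_2\rangle$ is the bilinear pairing, on $\K$ or on $L^2((0,\infty);\K)$. The operator $A(s)$ is symmetric for this pairing.
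\item For $j=-1,0,1$ and $\gamma\ge0$, the space $\K^j_\gamma$ has the norm $\|(1-\Delta_y)^{j/2}e^{\gamma\jy}g\|$, where $\jy=(1+|y|^2)^{1/2}$. We put $\K^j=\K^j_0$ and $\X^j=L^2((0,\infty);\K^j)$.
\item Primes on functions of $R$ denote derivatives. The letters $C$ and $c$ denote positive constants.
\end{enumerate}

\subsection{The Electronic Eigenvector}

Let $\psi(R)$ be a real, normalized eigenvector for $\E_{el}(R)$, with its sign chosen continuously. Let $r(R)$ be the reduced resolvent of $h(R)$ at $\E(R)$. The dilation $(U(R)g)(y)=R^{3N/2}g(Ry)$ freezes the Coulomb singularities. Up to the subtracted constant,
\begin{equation}\label{scaled}
UhU^{-1}=-\frac{\Delta_y}{2R^2}+\frac{W(1)+Z}{R}.
\end{equation}
Also $UBU^{-1}=R^{-2}(L^2+\kappa P^2)$, and
\[
\D:=U\pa_RU^{-1}=\pa_R-R^{-1}D,\qquad D=y\cdot\nabla_y+3N/2 .
\]

\begin{lem}\label{elec}
\begin{enumerate}
\item On each interval $[0,R_*]$, $\psi$ is Lipschitz with values in $\K^1_\gamma$ for some $\gamma>0$. Moreover, $L^2\psi(0)=\ell(\ell+1)\psi(0)$ for an integer $\ell\ge0$.
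\item $\E_{el}$ is analytic on $(0,\infty)$, and $|\pa_R^j\E_{el}(R)|\le C_jR^{-j}$ on $(0,R_*]$.
\item For each compact interval $I\subset(0,\infty)$ there is a $\gamma_0>0$ such that $U\psi$ and $UrU^{-1}$ extend holomorphically to a complex neighborhood of $I$. They take values in $\K^1_\gamma$ and in the bounded operators $\K^{-1}_\gamma\to\K^1_\gamma$, respectively, and are bounded uniformly for $0\le\gamma\le\gamma_0$.
\end{enumerate}
\end{lem}

\pf
For $p,q\in\R^3$,
\[
\left|\,|y_j-p|^{-1}-|y_j-q|^{-1}\right|\le|p-q|\,|y_j-p|^{-1}|y_j-q|^{-1}.
\]
So by Hardy's inequality, $W(R):\K^1\to\K^{-1}$ is Lipschitz in $R\ge0$. It is also form bounded relative to $-\Delta_y$ with bound zero, uniformly in $R$. The resolvent is therefore norm continuous, and by (H1) the gap above $\E_{el}$ has a positive lower bound on $[0,R_*]$.

As a map $\K^1\to\K^{-1}$, $h_{el}(R)$ changes by $O(\gamma)$ when we conjugate it by $e^{\gamma\jy}$. By a Neumann series, the contour integrals for the eigenprojection and the reduced resolvent remain bounded and Lipschitz as maps $\K^{-1}_\gamma\to\K^1_\gamma$ for small $\gamma$. This is the Combes-Thomas argument \cite{RS4}. It gives the first claim of part 1. Since $h_{el}(0)$ does not depend on $\hat x$, it commutes with $L^2$, and the second claim follows from simplicity. The same Neumann series, applied to the holomorphic family (\ref{scaled}), gives part 3.

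For real $\mu$, $h_{el}(e^\mu R)$ is unitarily equivalent to $-\frac12e^{-2\mu}\Delta_y+e^{-\mu}W(R)$, up to the subtracted constant. This family is holomorphic in $\mu$ and within $O(|\mu|)$ of $h_{el}(R)$, uniformly for $R\le R_*$. So $\mu\mapsto\E_{el}(e^\mu R)$ is holomorphic and uniformly bounded in a fixed disk. Cauchy's estimates give part 2.
\epf

On $\K$ we have $L=\mathbf J-L_{el}$. The components of $\mathbf J$ are bounded on the eigenspace of $\mathbf J^2$, and they commute with $\Delta_y$ and $\jy$. Those of $L_{el}$ are first order operators with linear coefficients. It follows that $\|L^2g\|_{\K^{-1}}\le C\|\jy^2g\|_{\K^1}$. Hence, for $0\le\gamma'<\gamma\le1$ and $j=0,1$,
\begin{equation}\label{loss}
\|Dg\|_{\K^{j-1}_{\gamma'}}\le\frac{C\,\|g\|_{\K^j_\gamma}}{\gamma-\gamma'},\qquad
\|(L^2+\kappa P^2)g\|_{\K^{-1}_{\gamma'}}\le\frac{C\,\|g\|_{\K^1_\gamma}}{(\gamma-\gamma')^2}.
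\end{equation}
We call $g(R)$ \emph{regular} if, locally on $(0,\infty)$, $Ug$ is smooth with values in some $\K^1_\gamma$, $\gamma>0$. By (\ref{loss}), $g$, $g'$, $g''$, and $Bg$ are then locally bounded in $\K^1$, $\K$, $\K^{-1}$, and $\K^{-1}$, respectively. Both $\psi$ and $r\psi'$ are regular.

\subsection{The Formal Expansion}

Fix a compact interval $I\subset(0,\infty)$ with $R_0$ in its interior. In this subsection and the next we conjugate everything by $U$, and keep the letters $h$, $B$, $\psi$, $r$. Put
\[
z=R-R_0,\qquad\phi(R)=\left|\int_{R_0}^R\sqrt{\E}\,dR'\right|,\qquad e_0=(2v+1)\omega .
\]
The function $\phi$ is analytic, $\phi'^2=\E$, $\phi''(R_0)=\omega$, and $\phi(0)=S/2$. We have
\begin{equation}\label{conj}
e^{s\phi}A(s)e^{-s\phi}=s(h-\E)+2\phi'\D+\phi''+s^{-1}T,\qquad T=-\D^2+B .
\end{equation}
We seek a formal eigenvector $\sum_ka_ks^{-k}$ of this operator, with formal eigenvalue $\sum_ke_ks^{-k}$. Proposition \ref{rays} will identify these $e_k$ with those of the main theorem. Write $a_k=\alpha_k\psi+a_k^\perp$, with $(\psi,a_k^\perp)=0$ and $a_{-1}=a_0^\perp=0$. For $k\ge1$, the equations complementary to $\psi$ give
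\begin{equation}\label{perp}
a_k^\perp=-r\Big[(2\phi'\D+\phi'')a_{k-1}+Ta_{k-2}-\sum_{j=0}^{k-1}e_ja_{k-1-j}\Big].
\end{equation}
To project along $\psi$, we use the antisymmetry of $D$ and $(\psi,\D\psi)=0$. These give
\[
(\psi,\D a_k)=\alpha_k'-(\D\psi,a_k^\perp),\qquad
-(\psi,Ta_k)=\alpha_k''-2(\D\psi,a_k)'-(T\psi,a_k).
\]
Let $\mathcal L=2\phi'\pa_R+\phi''-e_0$. The equations along $\psi$ are then $\mathcal L\alpha_0=0$ and, for $k\ge1$,
\begin{equation}\label{par}
\mathcal L\alpha_k-e_k\alpha_0=F_k'+G_k,
\end{equation}
where
\[
F_k=\alpha_{k-1}'-2(\D\psi,a_{k-1}),\qquad
G_k=2\phi'(\D\psi,a_k^\perp)-(T\psi,a_{k-1})+\sum_{j=1}^{k-1}e_j\alpha_{k-j}.
\]

Let $\Omega$ be a bounded, convex, open complex neighborhood of $I$. We take it so thin that lemma \ref{elec} applies, and $\phi'/z$ has no zeros, on a neighborhood of $\overline\Omega$. The residue of $(e_0-\phi'')/2\phi'$ at $R_0$ is $v$. We may therefore take $\alpha_0=z^v\beta$, where $\beta$ is holomorphic, has no zeros, and $\beta(R_0)=1$. For real $R<R_0$, integration of $\mathcal L\alpha_0=0$ gives
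\begin{equation}\label{alpha0}
\alpha_0=c_*\,\E^{-1/4}e^{-e_0\vartheta},\qquad\vartheta(R)=\int_0^R\frac{dR'}{2\sqrt{\E(R')}},\qquad c_*^2=\omega\Lambda^{2v+1}.
\end{equation}
The value of $c_*^2$ is found by letting $R\uparrow R_0$.

For $0<\lambda\le1/2$, let $\Omega_\lambda=R_0+(1-\lambda)(\Omega-R_0)$.

\begin{lem}\label{transport}
Let $F$ and $G$ be bounded and holomorphic on $\Omega_\lambda$. There are a unique number $e$ and a unique holomorphic $\alpha$ such that $\mathcal L\alpha-e\alpha_0=F'+G$ and the $z^v$ Taylor coefficient of $\alpha/\beta$ is zero. They satisfy
\[
|e|+\sup|\alpha|\le C(\sup|F|+\sup|G|),
\]
with suprema over $\Omega_\lambda$ and $C$ independent of $\lambda$.
\end{lem}

\pf
Put $\alpha=\beta g$ and $q=z/(2\phi'\beta)$. The equation becomes
\[
zg'-vg=q\,(F'+G+e\alpha_0).
\]
It has a power series solution exactly when the $z^v$ coefficient of the right side vanishes. The $z^v$ coefficient of $q\alpha_0$ is $1/2\omega$, so this determines $e$. Cauchy's estimates bound $e$, and they bound $g$ on a fixed small disk about $R_0$. Outside that disk we integrate
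\[
(z^{-v}g)'=z^{-v-1}q\,(F'+G+e\alpha_0)
\]
along radii. One integration by parts removes the derivative from $F$.
\epf

Equations (\ref{perp}) and (\ref{par}) now determine all the $a_k$ and $e_k$.

\subsection{Growth of the Coefficients}

\begin{prop}\label{gevrey}
There are $C,\gamma>0$ such that $|e_k|+\|a_k(R)\|_{\K^1_\gamma}\le C^{k+1}k!$ for all $k$ and all $R$ in a complex neighborhood of $I$.
\end{prop}

\pf
We use norms of Nagumo type \cite{Nag}, in which the domain and the exponential weight shrink together:
\[
|g|_{k,j}=\sup_{0<\lambda\le1/2}\ \lambda^k\sup_{R\in\Omega_\lambda}\|g(R)\|_{\K^j_{(1-\lambda)\gamma_0}} .
\]
For scalar functions we write $|g|_k$. These norms decrease in $k$, and $|g_1g_2|_{k+l,j}\le|g_1|_k\,|g_2|_{l,j}$. By convexity, $\operatorname{dist}(\Omega_\lambda,\pa\Omega_{\lambda'})\ge c(\lambda-\lambda')$ for $\lambda'<\lambda$. Take $\lambda'=\lambda(k+1)/(k+2)$. Cauchy's estimate and (\ref{loss}) then give, for $j=0,1$,
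\[
|\D g|_{k+1,j-1}\le C(k+1)\,|g|_{k,j},\qquad|Tg|_{k+2,-1}\le C(k+1)^2\,|g|_{k,1},
\]
and the analogous bound for derivatives of scalar functions.

Let $\nu_k=|a_k|_{k,1}+2^{-k}|e_k|$ and $\nu_{-1}=0$. From (\ref{perp}) and lemma \ref{elec},
\[
|a_k^\perp|_{k,1}\le C\Big(k\nu_{k-1}+k^2\nu_{k-2}+\sum_{j=0}^{k-1}\nu_j\nu_{k-1-j}\Big).
\]
From (\ref{par}) and lemma \ref{transport},
\[
|\alpha_k|_k+2^{-k}|e_k|\le C\Big(k\nu_{k-1}+|a_k^\perp|_{k,1}+\sum_{j=1}^{k-1}\nu_j\nu_{k-j}\Big).
\]
Divide by $k!$ and use $j!\,(k-j)!\le k!$. By induction, $\sum_{k\ge1}\nu_kX^k/k!$ is majorized by the power series $Y(X)$ with $Y(0)=0$ that solves
\[
Y=C\left((X+X^2)(\nu_0+Y)+X(\nu_0+Y)^2+Y^2\right).
\]
This series converges near $X=0$ by the implicit function theorem, so $\nu_k\le C^{k+1}k!$. Finally, $I\subset\Omega_\lambda$ for some $\lambda>0$.
\epf

For a series $\sum g_ks^{-k}$ with $\|g_k\|\le C^{k+1}k!$, define
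\begin{equation}\label{sum}
\tilde g(s)=s\int_0^{t_1}e^{-st}\sum_k\frac{g_k}{k!}\,t^k\,dt,\qquad t_1=\rho\,e^{-i\pi/4},
\end{equation}
where $\rho>0$ is small. Let $s$ lie in the closed first quadrant, with $|s|\ge1$. Then $\re(st)\ge|st|/\sqrt2$ on the path, and Taylor's formula gives the standard estimate (see \cite{Bal})
\[
\Big\|\tilde g(s)-\sum_{k<n}g_ks^{-k}\Big\|\le C^{n+1}n!\,|s|^{-n}\qquad\text{for all }n .
\]
Estimates of this form are preserved by sums and products. If the series is zero, we can choose $n$ proportional to $|s|$ and obtain a bound $O(e^{-c|s|})$. We apply (\ref{sum}) to $\sum a_ks^{-k}$ and $\sum e_ks^{-k}$, undo the dilation, and set
\[
\Psi^0=e^{-s\phi}\,U^{-1}\tilde a .
\]
This is regular and holomorphic in $s$. Since $|e^{-s\phi}|\le1$, (\ref{conj}) gives, throughout the closed first quadrant,
\begin{equation}\label{residual}
\sup_{R\in I}\ \|(A(s)-\tilde e(s))\Psi^0\|_{\K^{-1}}\le Ce^{-c|s|}.
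\end{equation}

\begin{lem}\label{norm}
Let $\chi$ be smooth, supported in $I$, and equal to $1$ near $R_0$. As $|s|\to\infty$ in the closed first quadrant,
\[
n(s):=(\chi\Psi^0,\chi\Psi^0)=n_v\,s^{-v-1/2}(1+o(1)),\qquad n_v=\sqrt{\pi/\omega}\ \frac{v!}{(2\omega)^v}.
\]
\end{lem}

\pf
Note that $\mathcal Lz^j=2\omega(j-v)z^j+O(z^{j+1})$. By induction in (\ref{perp}) and (\ref{par}), for $1\le k\le v/2$,
\[
a_k=c_kz^{v-2k}\psi(R_0)+O(z^{v-2k+1}),\qquad-4\omega k\,c_k=(v-2k+2)(v-2k+1)\,c_{k-1},
\]
with $c_0=1$. Indeed, $a_k^\perp$ and all terms on the right of (\ref{par}) other than $\alpha_{k-1}''$ are $O(z^{v-2k+1})$. So $p_v(X)=\sum c_kX^{v-2k}$ is the monic Hermite polynomial for the weight $e^{-\omega X^2}$.

If $g$ is smooth and supported in $I$, and $g=g_jz^j+O(z^{j+1})$, then stationary phase gives
\[
\int g\,e^{-2s\phi}\,dR=s^{-(j+1)/2}\Big(g_j\int X^je^{-\omega X^2}dX+o(1)\Big),
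\]
uniformly for $\re s\ge0$. Insert $\tilde a=\sum_{k\le v}a_ks^{-k}+O(|s|^{-v-1})$ in $n(s)$. Terms containing an $a_k$ with $k>v/2$ are $o(|s|^{-v-1/2})$. The others give $s^{-v-1/2}(\int p_v^2e^{-\omega X^2}dX+o(1))$, and the integral is $n_v$.
\epf

\section{Properties of the Hamiltonian for Complex Masses}\label{complex}

Since $T\ge0$ and $h\ge0$, the forms $A(s)$ on $\mathcal Q$ are closed and sectorial for $\sigma>0$. They form a holomorphic family of type (B), and
\begin{equation}\label{real}
\re A(s)=\sigma\left(|s|^{-2}T+h\right).
\end{equation}

\begin{lem}\label{eigen}
Let $0\le\theta<\pi/2$. For $|\arg s|\le\theta$ and $|s|$ large, the spectrum of $A(s)$ in the disk of radius $\omega$ about $e_0$ is a single, algebraically simple eigenvalue $e(s)$. It is holomorphic in $s$, and $e(s)=sE(\ep)$ for real $s$. If $\Pi$ is its Riesz projection, then $(A(s)-\mu)^{-1}(1-\Pi):\X^{-1}\to\X^1$ is bounded uniformly in $s$ and in $\mu$ in the disk.
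\end{lem}

\pf
Let $\lambda=s/|s|$. Change variables unitarily to $X=|s|^{1/2}(R-R_0)$, and extend functions by zero to $X\in\R$. Let $\Pi_0$ be the projection onto $\psi(R_0)$, and let $O_\lambda=-\lambda^{-1}\pa_X^2+\lambda\omega^2X^2$. We claim that
\begin{equation}\label{nrc}
\left\|(A(s)+1)^{-1}-(O_\lambda+1)^{-1}\otimes\Pi_0\right\|\to0
\end{equation}
uniformly in $\lambda$. The second operator is compact and norm continuous in $\lambda$. So it suffices to take sequences with $|s_n|\to\infty$, $\lambda_n\to\lambda$, and $g_n\to g$ weakly, and to show that $\Xi_n=(A(s_n)+1)^{-1}g_n$ converges strongly to $((O_\lambda+1)^{-1}\otimes\Pi_0)g$.

By (\ref{real}), $\langle\Xi_n,(|s_n|^{-1}T+|s_n|h+1)\Xi_n\rangle\le C$. This bounds $\|\pa_X\Xi_n\|$. By (H2) it also bounds $\int\min(X^2,|s_n|)\|\Xi_n\|^2dX$. By the electronic gap, the part of $\Xi_n$ orthogonal to $\psi(R)$ tends to zero on bounded sets of $X$. Hence the sequence is precompact in $L^2$. Each limit point has the form $\alpha(X)\psi(R_0)$, with $\alpha$ in the form domain of $O_\lambda$.

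Now pair the equation for $\Xi_n$ with $\varphi(X)\psi(R)$, where $\varphi\in C_c^\infty(\R)$. The term containing $B$ is $O(|s_n|^{-1/2})$, and $|s_n|\E(R)\to\omega^2X^2$ on the support of $\varphi$. In the limit, $(O_\lambda+1)\alpha=(\psi(R_0),g)$. This proves (\ref{nrc}).

The operators $O_\lambda$ form a holomorphic family with compact resolvent for $\re\lambda>0$, and they are unitarily equivalent for real $\lambda>0$. So their spectrum always consists of the algebraically simple eigenvalues $(2j+1)\omega$. Now (\ref{nrc}) gives the claims about $e(s)$. It also gives a uniform $L^2$ bound for the resolvent on the boundary of the disk. By (\ref{real}), $(A(s)+1)^{-1}:\X^{-1}\to\X^1$ is uniformly bounded. The resolvent identity, used twice, extends this bound to the boundary of the disk. The maximum principle then gives the last claim.
\epf

We now fix several objects.
\begin{enumerate}
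\item A function $V\ge0$ in $C_c^\infty(3R_0/4,\infty)$ with $V(R_0)>0$. It fills the well.
\item A number $d\in(0,S/4]$ with $(4d/R_0)^2\le\E/4$ on $[R_0/4,R_0/2]$.
\item A point $R_1>R_0$ with $\phi(R_1)\ge2S$.
\item A number $\delta\in(0,R_0/8)$ so small that $\phi_\delta:=\phi(2\delta)>S/2-d/4$. We may take $\delta$ as small as we like, and $\phi_\delta\to S/2$ as $\delta\to0$. Constants below may depend on $\delta$.
\item The interval $I=[\delta,R_1+1]$, and a real smooth $\chi$, supported in $I$, with $\chi=1$ on $[2\delta,R_1]$.
\end{enumerate}
Let $\Psi=\chi\Psi^0$. Let $f$ be the part of
\[
[A,\chi]\Psi^0=-s^{-1}(2\chi'\pa_R+\chi'')\Psi^0
\]
that is supported in $[\delta,2\delta]$. By (\ref{residual}),
\begin{equation}\label{ff}
(A-\tilde e)\Psi=f+f_1,\qquad\|f\|\le Ce^{-\sigma\phi_\delta},\qquad\|f_1\|_{\X^{-1}}\le C(e^{-2S\sigma}+e^{-c|s|}).
\end{equation}

Define $\|g\|_s^2=\langle g,(|s|^{-2}T+h+V)g\rangle$, and let $\|\cdot\|_{s,*}$ be the dual norm. We have $h+V\ge c>0$ and $h\ge-\frac14\Delta_y-C$. Therefore
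\begin{equation}\label{dual}
\|g\|_{\X^1}\le C\|g\|_s,\qquad\|g\|_{s,*}\le C\|g\|_{\X^{-1}},\qquad\|s^{-1}g'\|_{s,*}\le\|g\|.
\end{equation}

\begin{lem}\label{filled}
If $\sigma_0$ is large, then $w=(A+sV-\tilde e)^{-1}f$ exists and is holomorphic in the quarter plane $Q=\{\sigma\ge\sigma_0,\ \tau\ge0\}$. There
\[
\|w\|_s\le Ce^{-\sigma\phi_\delta},\qquad\|w\|_{L^2(R\ge R_0/2)}\le Ce^{-\sigma(\phi_\delta+d)}.
\]
\end{lem}

\pf
Let $\eta(R)$ equal $0$ for $R\le R_0/4$, equal $d$ for $R\ge R_0/2$, and be linear in between. Conjugation by $e^{s\eta}$ adds to $A$ the term $-s\eta'^2$ and an anti-Hermitian first order term. So
\[
\re\langle g,e^{s\eta}(A+sV-\tilde e)e^{-s\eta}g\rangle=\sigma\left(\|g\|_s^2-\|\eta'g\|^2\right)-(\re\tilde e)\|g\|^2\ge\frac\sigma2\,\|g\|_s^2
\]
in $Q$, since $\tilde e$ is bounded there. The same holds with $\eta$ replaced by $0$. The Lax-Milgram theorem gives both estimates, because $\eta=0$ on the support of $f$.
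\epf

We increase $\sigma_0$ so that $n(s)=(\Psi,\Psi)$ has no zeros in $Q$, and define
\begin{equation}\label{G}
G(s)=\frac{(\Psi-w,f)}{s\,n(s)} .
\end{equation}
This function is holomorphic in $Q$. On the support of $f$ we have $\Psi=O(e^{-\sigma\phi_\delta})$, so
\begin{equation}\label{Gbound}
|G(s)|\le C|s|^{v-1/2}e^{-2\sigma\phi_\delta}\qquad\text{in }Q .
\end{equation}
Write $\mathsf E(s)=e(s)/s$ and $\tilde{\mathsf E}(s)=\tilde e(s)/s=\int_0^{t_1}e^{-st}b(t)\,dt$.

\begin{prop}\label{rays}
There is a $c>0$, independent of $\theta$, such that on each ray $\arg s=\theta\in[0,\pi/2)$,
\[
\mathsf E(s)=\tilde{\mathsf E}(s)+G(s)+O\left(e^{-(S+d)\sigma}+e^{-c|s|}\right).
\]
In particular, $E(\ep)\sim\sum e_k\ep^{2k+2}$.
\end{prop}

\pf
Let $\Psi^\sharp=\Psi-w$. Then $(A-\tilde e)\Psi^\sharp=f^\sharp$, where $f^\sharp=f_1+sVw$. By lemma \ref{eigen}, $\Psi^\perp=(1-\Pi)\Psi^\sharp$ satisfies $\|\Psi^\perp\|_{\X^1}\le C\|f^\sharp\|_{\X^{-1}}$. Since $A$ and $\Pi$ are symmetric for the bilinear pairing,
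\[
(e-\tilde e)\left[(\Psi^\sharp,\Psi^\sharp)-(\Psi^\perp,\Psi^\perp)\right]=(\Psi^\sharp,f^\sharp)-(\Psi^\perp,f^\sharp).
\]
Expanding $(\Psi-w,(A-\tilde e)(\Psi-w))$ gives
\[
(\Psi^\sharp,f^\sharp)=(\Psi-w,f)+(\Psi-2w,f_1)-s\,(w,Vw).
\]
Also $(\Psi^\sharp,\Psi^\sharp)=n(s)+O(e^{-\sigma\phi_\delta})$. On the ray, $\sigma$ is proportional to $|s|$. So (\ref{ff}), (\ref{Gbound}), and lemmas \ref{norm} and \ref{filled} give
\[
|\mathsf E-\tilde{\mathsf E}-G|\le C|s|^C\left(e^{-3\sigma\phi_\delta}+e^{-2\sigma(\phi_\delta+d)}+e^{-2S\sigma}+e^{-c|s|}\right),
\]
with the $c$ of (\ref{residual}). Each of $3\phi_\delta$, $2(\phi_\delta+d)$, and $2S$ is strictly larger than $S+d$. We absorb the power of $|s|$ after halving $c$.
\epf

\section{The Reflection at the Nuclear Collision}\label{collision}

In this section $\sigma\ge\sigma_0$ is fixed and $\tau\to+\infty$. Error terms may depend on $\sigma$ unless we say otherwise. For $0<R\le3R_0/4$, put
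\[
\zeta(R)=\int_0^R\sqrt\E\,dR'=\frac S2-\phi(R),\qquad\xi(R)=s\zeta(R)-e_0\vartheta(R),
\]
with $\vartheta$ as in (\ref{alpha0}). Then on $[\delta,3R_0/4]$,
\begin{equation}\label{incoming}
\Psi^0=c_*e^{-Ss/2}\,\E^{-1/4}e^\xi\,\psi+O(|s|^{-1}).
\end{equation}
This relation remains valid after applying $s^{-1}\pa_R$. We must extend the wave (\ref{incoming}) to $R=0$. With $\ell$ from lemma \ref{elec}, let
\[
u(R)=(s/\xi')^{1/2}\,(2\pi\xi)^{1/2}\,I_{2\ell+1}(\xi),
\]
where $I_\mu$ is the modified Bessel function.

\begin{lem}\label{bessel}
On $(0,3R_0/4]$,
\begin{gather}
u''=\left(s^2\E-se_0+\frac{\ell(\ell+1)}{R^2}+O(R^{-1})\right)u,\label{ode}\\
|u|\le C\min(|s|^{3/2}R,\ R^{1/4}),\qquad|u'|\le C\min(|s|^{3/2},\ |s|R^{-1/4}).\label{ubound}
\end{gather}
On compact subintervals,
\begin{equation}\label{reflect}
u=\E^{-1/4}\left(e^\xi-i\,e^{-\xi}\right)+O(|s|^{-1}),
\end{equation}
and this remains valid after applying $s^{-1}\pa_R$.
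\end{lem}

\pf
Let $\mu=2\ell+1$. Bessel's equation gives
\[
\frac{u''}{u}=\xi'^2+\left(\mu^2-\tfrac14\right)\left(\frac{\xi'}{\xi}\right)^2+\xi'^{1/2}\left(\xi'^{-1/2}\right)'' .
\]
The first term is $s^2\E-se_0+e_0^2/4\E$. By part 2 of lemma \ref{elec},
\[
\xi'=s\sqrt{Z/R}\,(1+O(R)),\qquad\xi=2s\sqrt{ZR}\,(1+O(R)),
\]
where the $j$-th derivative of each $O(R)$ is $O(R^{1-j})$, uniformly for large $\tau$. So the other two terms add up to
\[
\frac{\mu^2-1/4}{4R^2}-\frac3{16R^2}+O(R^{-1})=\frac{\ell(\ell+1)}{R^2}+O(R^{-1}).
\]

For large $\tau$, $\arg\xi$ is near $\pi/2$ and $\re\xi$ is bounded. In that region, the standard expansion \cite[chapter 7]{Olv} reads
\[
(2\pi\xi)^{1/2}I_\mu(\xi)=e^\xi+i\,e^{i\pi\mu}e^{-\xi}+O(|\xi|^{-1}),
\]
and it may be differentiated. Since $\mu$ is odd, this gives (\ref{reflect}). Since $\mu\ge1$, we also have $|I_\mu(\xi)|\le C\min(|\xi|,|\xi|^{-1/2})$ and $|I_\mu'(\xi)|\le C\min(1,|\xi|^{-1/2})$. These give (\ref{ubound}).
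\epf

Note that the reflection coefficient $-i$ in (\ref{reflect}) does not depend on $\ell$.

Fix a smooth $\chi_2$ that equals $1$ for $R\le R_0/2$ and $0$ for $R\ge3R_0/4$. For $0<\varrho<\delta/2$, let $\chi_1$ be smooth, with values in $[0,1]$, equal to $0$ for $R\le\varrho$ and to $1$ for $R\ge2\varrho$. Define
\[
\Phi=c_*e^{-Ss/2}\left(u\,\psi+2s^{-2}u'\,\chi_1\,r\psi'\right).
\]
The second term is the first adiabatic correction, switched off near the collision. By (\ref{ubound}) and lemma \ref{elec}, $\chi_2\Phi\in\mathcal Q$.

\begin{lem}\label{through}
$\displaystyle\limsup_{\tau\to\infty}\|\chi_2(A-\tilde e)\Phi\|_{s,*}\le C\varrho^{1/4}$, with $C$ independent of $\varrho$.
\end{lem}

\pf
The factor $c_*e^{-Ss/2}$ has constant modulus, and $\tilde e-e_0=O(|s|^{-1})$. So we may drop the factor and replace $\tilde e$ by $e_0$. By (\ref{ode}),
\begin{equation}\label{terms}
(A-e_0)(u\psi)=s^{-1}u\left[O(R^{-1})\psi+\left(B-\frac{\ell(\ell+1)}{R^2}\right)\psi\right]-s^{-1}\left[u'\psi'+(u\psi')'\right].
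\end{equation}
By part 1 of lemma \ref{elec} and (\ref{loss}),
\[
(L^2-\ell(\ell+1))\psi(R)=(L^2-\ell(\ell+1))(\psi(R)-\psi(0))=O(R)\quad\text{in }\K^{-1}.
\]
So the first bracket in (\ref{terms}) is $O(R^{-1})$ in $\K^{-1}$. Splitting the integral at $R=|s|^{-2}$, we find from (\ref{ubound}) that $\|u/R\|_{L^2}\le C|s|^{1/2}$. By (\ref{dual}), the first term of (\ref{terms}) contributes $O(|s|^{-1/2})$.

In the second bracket write $\psi'=(1-\chi_1)\psi'+\chi_1\psi'$. Since $\psi'$ is bounded, (\ref{dual}) and (\ref{ubound}) show that the first part contributes at most
\[
C\left(\|s^{-1}u'\|_{L^2(0,2\varrho)}+\|u\|_{L^2(0,2\varrho)}\right)\le C\varrho^{1/4}.
\]
The second part contributes $-2s^{-1}u'\chi_1\psi'-s^{-1}u(\chi_1\psi')'$. For fixed $\varrho$, the last term is $O(|s|^{-1})$ in $\X^{-1}$.

It remains to cancel $-2s^{-1}u'\chi_1\psi'$. The function $g=\chi_1r\psi'$ is regular. Since $(\psi,\psi')=0$, it satisfies $(h-\E)g=\chi_1\psi'$. For $R\ge\varrho$ we have $\pa_R^ju=O(|s|^j)$ and $u'''=s^2\E u'+O(|s|^2)$. Hence, in $\X^{-1}$,
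\[
(A-e_0)(2s^{-2}u'g)=2s^{-1}u'(h-\E)g+O(|s|^{-1})=2s^{-1}u'\chi_1\psi'+O(|s|^{-1}).
\]
\epf

\begin{prop}\label{vertical}
There are $C,c>0$, independent of $\sigma\ge\sigma_0$, such that
\[
\limsup_{\tau\to\infty}\left|\,s^{1/2-v}e^{Ss}\,G(s)-\frac{2i\,c_*^2}{n_v}\,\right|\le Ce^{-c\sigma}.
\]
\end{prop}

\pf
Let $\Xi=\chi_2(\Psi-\Phi)\in\mathcal Q$. By symmetry, $(f,\Xi)=(w,(A+sV-\tilde e)\Xi)$. Now $V=0$ on the support of $\chi_2$, and $\chi_2=1$ on the support of $f$. Using (\ref{ff}), we obtain
\begin{equation}\label{green}
(\Psi-w,f)=(f,\Phi)+\big(w,\ \chi_2f_1-\chi_2(A-\tilde e)\Phi\big)+\big(w,\ [A,\chi_2](\Psi^0-\Phi)\big).
\end{equation}
On the support of $\chi_2$, $f_1$ is $O(e^{-c|s|})$ by (\ref{residual}). So by lemmas \ref{filled} and \ref{through}, the middle term has $\limsup$ at most $C_\sigma\varrho^{1/4}$.

For the last term, (\ref{incoming}) and (\ref{reflect}) show that on $[R_0/2,3R_0/4]$,
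\[
\Psi^0-\Phi=i\,c_*e^{-Ss/2}\E^{-1/4}e^{-\xi}\psi+O(|s|^{-1}),
\]
also after applying $s^{-1}\pa_R$. By lemma \ref{filled}, the $\limsup$ of that term is at most
\[
Ce^{-\sigma(\phi_\delta+S/2+\zeta(R_0/2))}=Ce^{-S\sigma}e^{-c\sigma},\qquad c=\zeta(R_0/2)-\zeta(2\delta)>0 .
\]
Here $C$ is independent of $\sigma$ and $\varrho$.

For the first term, (\ref{incoming}) gives
\[
f=-2c_*e^{-Ss/2}\chi'\,\E^{1/4}e^\xi\psi+O(|s|^{-1})
\]
on $[\delta,2\delta]$. With (\ref{reflect}) and the Riemann-Lebesgue lemma,
\[
e^{Ss}(f,\Phi)=-2c_*^2\int_\delta^{2\delta}\chi'\,(e^{2\xi}-i)\,dR+O(|s|^{-1})\ \longrightarrow\ 2i\,c_*^2 .
\]
The left side of (\ref{green}) does not depend on $\varrho$. We let $\varrho\to0$, and then use (\ref{G}) and lemma \ref{norm}.
\epf

\section{Proof of the Main Theorem}\label{proof}

Proposition \ref{gevrey} shows that $b$ converges near $0$. It is real on the real axis, because the $e_k$ are the asymptotic coefficients of a real function. For a large real $s_0$, define
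\[
M(t)=\int_{s_0}^\infty e^{st}\,\mathsf E(s)\,ds,\qquad\re t<0 .
\]
We will recover $b$ from the boundary values of $M$.

\medskip\noindent{\bf Step 1: $M$ near $t=0$.}
Take $\theta=0$ in proposition \ref{rays}, use (\ref{Gbound}), and move the endpoint $t_1$ to $\rho$ along an arc. For real $s$ we get
\[
\mathsf E(s)=\int_0^\rho e^{-st'}b(t')\,dt'+O(e^{-cs}).
\]
Therefore
\[
M(t)=\int_0^\rho\frac{e^{s_0(t-t')}}{t'-t}\,b(t')\,dt'+M_0(t),
\]
where $M_0$ is holomorphic for $\re t<c$ and real on the real axis. Continuing through the upper half plane, we find
\begin{equation}\label{jump}
b(t)=\frac1\pi\im M(t+i0)
\end{equation}
for small $t>0$.

\medskip\noindent{\bf Step 2: Continuation along $(0,S)$.}
Fix $\delta$. Choose $\theta$ so close to $\pi/2$ that $(S+d)\cos\theta\le c$, with $c$ from proposition \ref{rays}. On the ray $\arg s=\theta$ we then have
\begin{equation}\label{split}
\mathsf E=\tilde{\mathsf E}+G+O(e^{-(S+d)\sigma}).
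\end{equation}
For $t$ in the open second quadrant, lemma \ref{eigen} lets us rotate the contour defining $M$ onto this ray. Bounded pieces of contour contribute entire functions of $t$, and we ignore them. We integrate the three terms of (\ref{split}) separately.

The term $\tilde{\mathsf E}$ contributes
\[
\int_0^{t_1}\frac{e^{s_0(t-t')}}{t'-t}\,b(t')\,dt' .
\]
This is holomorphic off the segment $[0,t_1]$, which meets the closed upper half plane only at $0$.

A term that is $O(e^{-t_*\sigma})$ on the ray contributes a function that is holomorphic for $\re t-\tan\theta\,\im t<t_*$. This half plane contains $\{\im t\ge0,\ \re t<t_*\}$. For the error term in (\ref{split}) we may take $t_*=S+d$. For $G$, (\ref{Gbound}) allows any $t_*<2\phi_\delta$.

So $M$ continues through the upper half plane and across $(0,2\phi_\delta)$. Since $\delta$ is arbitrary, it continues across $(0,S)$. Thus $\im M(t+i0)$ is real analytic on $(0,S)$. It follows that $b$ continues analytically along $[0,S)$, and that (\ref{jump}) holds on $(0,S)$.

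\medskip\noindent{\bf Step 3: The singularity at $S$.}
Keep $\delta$ fixed. The function $G$ is holomorphic and polynomially bounded in $Q$. So, for $t$ in the open second quadrant, we can rotate its contour further, onto any vertical line $\re s=\sigma\ge\sigma_0$. By analytic continuation,
\[
M(t)=\int_\sigma^{\sigma+i\infty}e^{st}\,G(s)\,ds+M_\sigma(t)\qquad(\im t>0,\ \re t<S),
\]
where $M_\sigma$ is holomorphic in a neighborhood of $t=S$.

Let $\varphi\in C_c^\infty(0,\infty)$ be real, and let $\hat\varphi(p)=\int e^{-pX}\varphi(X)\,dX$. This decreases faster than any power of $|p|$ in the half plane $\re p\ge0$. As $\lambda\downarrow0$,
\[
\int M(S-\lambda X+i0)\,\varphi(X)\,dX=\int_\sigma^{\sigma+i\infty}e^{Ss}\,G(s)\,\hat\varphi(\lambda s)\,ds+O(1).
\]
We multiply by $\lambda^{v+1/2}$ and insert proposition \ref{vertical}. Any bounded range of $\tau$ contributes $o(1)$. For the main term, Cauchy's theorem gives
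\[
\lambda^{v+1/2}\int_\sigma^{\sigma+i\infty}s^{v-1/2}\hat\varphi(\lambda s)\,ds=\int_{\lambda\sigma}^\infty p^{v-1/2}\hat\varphi(p)\,dp\ \longrightarrow\ \Gamma(v+\tfrac12)\int X^{-v-1/2}\varphi(X)\,dX .
\]
The same integral with absolute values is bounded by a constant that depends only on $\varphi$ and $v$. Hence
\[
\limsup_{\lambda\downarrow0}\left|\lambda^{v+1/2}\!\int M(S-\lambda X+i0)\,\varphi\,dX-\frac{2i\,c_*^2}{n_v}\,\Gamma(v+\tfrac12)\!\int X^{-v-1/2}\varphi\,dX\right|\le C_\varphi e^{-c\sigma}.
\]
The left side does not depend on $\sigma$, so it is zero. Taking imaginary parts and using (\ref{jump}), we obtain (\ref{blowup}) with
\[
C_v=\frac{2c_*^2\,\Gamma(v+\frac12)}{\pi\,n_v}.
\]
By (\ref{alpha0}) and lemma \ref{norm}, this is the constant in the theorem. Part 2 is proved.

If $b$ were bounded on $[0,S)$, the left side of (\ref{blowup}) would vanish. So $b$ has no analytic continuation through $S$, and its radius of convergence is at most $S$. This proves part 3.

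\medskip\noindent{\bf Step 4: Recovery of the energy.}
Fix $t\in(0,S)$ and choose $\delta$ with $2\phi_\delta>t$. Take $\rho$ in (\ref{sum}) so small that $\re t_1<t$ and $b$ is holomorphic near the rectangle with opposite corners $0$ and $t+i\im t_1$. Choose $\theta$ as in step 2, and also so that $|\im t_1|\tan\theta\ge t$.

The difference $\int_0^te^{-st'}b(t')\,dt'-\tilde{\mathsf E}(s)$ is an integral along the broken line from $t_1$ to $t+i\im t_1$ to $t$. If $\arg s=\theta$, then $|e^{-st'}|\le e^{-t\sigma}$ on that line. So by (\ref{split}) and (\ref{Gbound}), the function
\[
e^{ts}\left(\mathsf E(s)-\int_0^te^{-st'}b(t')\,dt'\right)
\]
is bounded on the ray $\arg s=\theta$. By complex conjugation it is bounded on $\arg s=-\theta$. Between these rays, for large $|s|$, it is holomorphic and of exponential type. The angle between the rays is less than $\pi$, so the Phragmen-Lindelof theorem shows that it is bounded on the real axis. This is (\ref{recover}), and the proof is complete.
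\epf

\section*{Appendix}

We verify the claims of remarks 1 and 2. Here we do not subtract a constant from $h_{el}$.

Let $N\le2$ and $N\le Z_1+Z_2$, or let $N=1$ with arbitrary positive charges. Fix $x\in\R^3$, where $x=0$ is allowed. By Zhislin's theorem, the clamped Hamiltonian on $L^2(\R^{3N})$ has an isolated lowest eigenvalue. By the Perron-Frobenius theorem, this eigenvalue is simple and has a positive eigenfunction $\psi_0(x;y)$. See \cite{RS4} for both facts. When $N=2$, $\psi_0$ is symmetric in the electrons, so it belongs to a spin singlet. It is also invariant under simultaneous rotations and inversions of $x$ and $y$.

For a fixed spin state, the lowest eigenspace of $h_{el}(R)$ thus consists of the functions $g(\hat x)\psi_0(R\hat x;y)$ with $g\in L^2(S^2)$. On this space $\mathbf J$ acts only on $g$. Fixing $J$ and $J_z=0$ leaves only the spherical harmonic $g=Y_J^0$. So (H1) holds in the corresponding class.

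Now let $N=1$ and $Z_1=Z_2=q\in(0,1]$. Let $\E_1(R)$ be the electronic energy for $q=1$, without the nuclear repulsion. By scaling,
\[
\E(R)=q^2F_q(qR),\qquad F_q(R)=\frac qR+\E_1(R).
\]
We have $F_q(R)\to+\infty$ as $R\to0$, and $F_q(R)\to-1/2$ as $R\to\infty$ \cite{MS}. Also $\inf F_q\le\inf F_1<-1/2$, by the classical trial function formed from two hydrogen orbitals. So the infimum is attained, and it lies below the limit at infinity.

The function $q\mapsto\min F_q$ is concave. Every minimizer $R$ provides a supporting line of slope $1/R$. The minimizer is therefore unique wherever this function is differentiable, which excludes only countably many $q$. Finally, $R^2F_q'(R)=R^2\E_1'(R)-q$. So $F_q$ has a degenerate critical point only if $q$ is a critical value of the analytic function $R^2\E_1'(R)$, and there are at most countably many such values. For all other $q$, (H2) holds.

\end{document}
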